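\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\calE}{\mathcal E}
\newcommand{\calK}{\mathcal K}
\newcommand{\calR}{\mathcal R}
\newcommand{\eps}{\epsilon}
\newcommand{\nn}{\mathbf n}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\medskip}

\title{Non-uniqueness for the Vlasov--Poisson System on Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weak solutions to the Vlasov--Poisson system on $\R^d$ are unique when their density is bounded. We show that this is false on smooth bounded convex domains with specularly reflecting, perfectly conducting walls, in every dimension $d\ge2$. Uniqueness can even fail for solutions with bounded velocities and continuous initial data supported away from the wall, either for two species on a smooth convex domain, or for one species on a convex domain that is $C^{1,\alpha}$ for all $\alpha<1$. Our examples echo the link between uniqueness and finite time arrival of particles at a singular set, developed for the Euler equations by Han and Zlato\v s. We prescribe the tangent to the wall so that particles can reach the grazing set, where a chain of small mirrors amplifies an electric field that starts from zero. We also prove uniqueness for one species with bounded data compactly supported away from the grazing set, on every convex domain with log-Lipschitz curvature. Each of our examples violates exactly one hypothesis of this result.
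\end{abstract}

\maketitle

\section{Introduction}

A dilute plasma in a container $\Omega\subseteq\R^d$ is described, when collisions and magnetic effects can be ignored, by the Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_t f_q+v\cdot\nabla_x f_q+qE\cdot\nabla_v f_q=0,\qquad E=\calE[\rho],\qquad \rho=\sum_{q\in Q}q\int_{\R^d}f_q\,dv.
\end{equation}
Here $f_q(t,x,v)\ge0$ is the distribution of particles with charge $q$, and $Q$ is either $\{1\}$ ({\it one species}) or $\{1,-1\}$ ({\it two species}). We take the wall to be a grounded conductor, so that
\[
\calE[\rho](x):=-\int_\Omega\nabla_xG(x,y)\rho(y)\,dy,
\]
with $G\ge0$ the Dirichlet Green's function of $-\Delta$. Particles obey the {\it specular reflection} law
\begin{equation}\label{spec}
f_q(t,x,v)=f_q\big(t,x,v-2(v\cdot\nn(x))\nn(x)\big)\qquad\text{for }x\in\partial\Omega,
\end{equation}
where $\nn$ is the outer unit normal. Their motion is singular at the {\it grazing set}
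\[
\Gamma_0:=\{(x,v)\in\partial\Omega\times\R^d\,|\,v\cdot\nn(x)=0\}.
\]
The system is a kinetic relative of the 2D Euler equations, with bounded density playing the role of bounded vorticity. We ask whether the analog of Yudovich's uniqueness theorem \cite{Yud} holds for it.

\head{Earlier Work on Existence and Uniqueness}

On the whole space the answer is yes. Robert \cite{Rob} proved uniqueness of bounded compactly supported solutions, Loeper \cite{Loe} showed that a bounded density suffices, and Miot \cite{Mio} allowed mildly unbounded ones.

On bounded domains, weak solutions were constructed by Ben Abdallah \cite{BA} and Weckler \cite{Wec}. Their traces were studied by Mischler \cite{Mis}, and their Lagrangian structure by Fern\'andez-Real \cite{FR}. Hwang and Schaeffer \cite{HS} obtained a uniqueness theorem for weak solutions in one dimension. In higher dimensions the theory concerns classical solutions. Following work of Guo \cite{Guo} on the half-space, global well-posedness on smooth uniformly convex domains was proved by Hwang and Vel\'azquez \cite{HV}, and for conducting walls by Hwang, Jung, and Vel\'azquez \cite{HJV}. Cesbron and Iacobelli \cite{CI} treated uniformly convex $C^{2,1}$ domains. These three papers consider one species and compactly supported data that are at least $C^1$ and constant near $\Gamma_0$. To our knowledge, it has remained open whether the theorems of Robert and Loeper hold with reflecting walls when $d\ge2$, even on smooth convex domains.

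For the Euler equations on rough domains, Han and Zlato\v s \cite{HZ}, building on \cite{LZ}, proved uniqueness for vorticity that is initially constant near the boundary (see \cite{AN} for general data on a smaller class of domains). They use a one-sided condition on the tangent angle to obtain an Osgood bound on the approach of particles to the boundary, and then show that weak solutions are carried by these particles. By prescribing the tangent angle, they also build domains on which particles do arrive in finite time. Their uniqueness theorem covers all convex domains. Our uniqueness proof follows the first half of this approach with $\Gamma_0$ in place of the boundary. Our examples loosely resemble the second half, and show that convexity is not enough for \eqref{VP}.

\head{Setting and Main Results}

A {\it weak solution} on $[0,T]$ with data $f_{q,0}$ consists of bounded functions $f_q\ge0$ with bounded densities $\int f_q\,dv$, such that
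\[
\int_0^T\!\!\iint f_q\,(\partial_t\varphi+v\cdot\nabla_x\varphi+qE\cdot\nabla_v\varphi)\,dxdvdt=-\iint f_{q,0}\,\varphi(0,\cdot)\,dxdv
\]
for all compactly supported Lipschitz $\varphi$ on $[0,T)\times\bar\Omega\times\R^d$ that satisfy \eqref{spec}. A {\it trajectory} is a solution to $\ddot X=qE(t,X)$ whose velocity $V=\dot X$ is reflected at $\partial\Omega$. A reflection is {\it transversal} if $V\cdot\nn\ne0$.

\begin{theorem}\label{T1}
Let $d\ge2$. In each of the following cases there are a bounded convex domain $\Omega\subseteq\R^d$ and continuous initial data, supported in $\Omega\times\R^d$, for which \eqref{VP}--\eqref{spec} has two different weak solutions on $[0,1]$.

(i) There is one species, $\partial\Omega$ is $C^\infty$, and both solutions are $O(|v|^{-p})$ for each $p>0$, uniformly in $(t,x)$.

(ii) There is one species, $\partial\Omega$ is $C^{1,\alpha}$ for all $\alpha<1$, the data belong to $C_c(\Omega\times\R^d)$, and both solutions vanish for $|v|>3$.

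(iii) There are two species, $\partial\Omega$ is $C^\infty$, we have $f_{1,0}=f_{-1,0}\in C_c(\Omega\times\R^d)$, and both solutions vanish for $|v|>3$.
\end{theorem}

{\it Remarks.} 1. Part (i) shows that Loeper's theorem fails on smooth convex domains. Parts (ii) and (iii) show that Robert's theorem fails as well, and that the Euler result of \cite{HZ} for general convex domains has no analog here.

2. In (iii), one solution has $E\equiv0$. In the other, a neutral plasma creates an electric field spontaneously.

3. Parts (i) and (ii) also hold for the attractive force $-\calE[\rho]$. One only needs to replace each $(-1)^k$ in the proof by $1$.
\smallskip

Our second result shows that these examples are minimal, in the sense that each violates a single hypothesis of a uniqueness theorem. Let $\mu(r):=r\max\{1,-\ln r\}$, and call a function {\it log-Lipschitz} if it has modulus of continuity $C\mu$.

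\begin{theorem}\label{T2}
Let $\Omega\subseteq\R^d$ be a bounded convex domain whose boundary is $C^2$ with log-Lipschitz second derivatives. Consider one species, with bounded initial data whose support is compact and disjoint from $\Gamma_0$. Then for each $T>0$ there is at most one weak solution on $[0,T]$ with bounded velocity support.
\end{theorem}

{\it Remarks.} 1. Unlike the uniqueness statements in \cite{CI,HJV}, this needs neither uniform convexity nor regularity of the data. We make no claim about global existence in this class.

2. We do not decide uniqueness for one species on a smooth convex domain when the data are compactly supported but meet $\Gamma_0$. We also do not know whether Theorem \ref{T1} holds with $C^1$ data.
\smallskip

The wall in Theorem \ref{T1} contains a sequence of ever smaller curved mirrors, separated by flat sides. One packet of particles skims along each mirror, with smaller mirrors visited earlier. The $k$-th packet follows $2^{N_k}$ different itineraries, and each of them stretches displacements by about $\Lambda^{N_k}$ and occupies a phase space volume of about $\Lambda^{-N_k}$. A small field acting on the incoming packet can therefore produce an outgoing dipole that is about $2^{N_k}$ times larger, and this dipole acts on packet $k-1$. Since $N_k$ grows exponentially, the gain exceeds all losses due to the small size and flatness of the mirrors.

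Several ingredients are known from elsewhere. Convex billiard trajectories with infinitely many reflections in finite time appear in \cite{Hal,Tay}. The itineraries form a horseshoe near an anti-integrable limit \cite{AA}. The passing of a signal through many scales recalls plasma echoes \cite{MV} and Depauw's example \cite{Dep}. Lemma \ref{L4} is a low regularity form of the velocity lemmas of \cite{Guo,HV}, and the last step in the proof of Theorem \ref{T2} is the classical Lagrangian argument \cite{MP}.

\head{Plan of the Paper}

Section \ref{S2} derives Theorem \ref{T1} from two lemmas. The main one, Lemma \ref{L2}, describes a single mirror and is proved in Section \ref{S3}. Theorem \ref{T2} is proved in Section \ref{S4}, and the technical Lemma \ref{L1} in Section \ref{S5}.

\section{Proof of Theorem \ref{T1}}\label{S2}

On any bounded convex domain we have (see \cite{Fro,GW})
\begin{equation}\label{green}
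|\nabla_xG(x,y)|\le C|x-y|^{1-d},\qquad|\nabla_x\nabla_yG(x,y)|\le C|x-y|^{-d}.
\end{equation}
So $\|\calE[\rho]\|_\infty\le C\|\rho\|_\infty$. If $\rho$ and $\tilde\rho$ are push-forwards of one positive measure under two maps that differ by at most $r$, then also
\begin{equation}\label{move}
\|\calE[\tilde\rho]-\calE[\rho]\|_\infty\le C(\|\rho\|_\infty+\|\tilde\rho\|_\infty)\mu(r).
\end{equation}
Indeed, use the first bound in \eqref{green} for particles within distance $2r$ of $x$, and the second for the others.

Next, suppose that $\ell\le1$ and that $\partial\Omega\cap B(x,\ell)$, dilated by $\ell^{-1}$, has bounded $C^{2,1/2}$ norm. Schauder estimates then give $|\nabla_x^2G(\cdot,y)|\le C\ell^{-1}|\cdot-y|^{-d}$ on $\Omega\cap B(x,\frac\ell2)$, and the same splitting yields
\begin{equation}\label{loglip}
|\calE[\rho](x)-\calE[\rho](x')|\le C\ell^{-1}\|\rho\|_\infty\,\mu(|x-x'|).
\end{equation}

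\head{The Domains}

Let $\kappa:=10^{-3}$, and let $K$ be a large constant depending only on $d$, to be fixed in Section \ref{S3}. Put $\Lambda:=\frac{512}9K^3$ and $\nu:=\ln\Lambda+\kappa$, and define
\[
N_k:=\big\lceil(1+10\kappa/\nu)^k\big\rceil,\qquad\sigma_k:=e^{-\nu N_k}=\Lambda^{-N_k}e^{-\kappa N_k},\qquad\theta_k:=1/k!.
\]
Let $(\eps_k,v_k)$ be $(1,k!)$ in case (i), $(1/k!,1)$ in case (ii), and $(1,1)$ in case (iii). Finally, let
\[
r_k:=2^{-k}\eps_k,\qquad\ell_k:=8^{-k}\eps_k,\qquad t_k:=4^{-k}\eps_k/v_k.
\]
Packet $k$ will have speed about $v_k$, and at time $t_k$ it will meet a mirror at $x_1=-r_k$ with period $\ell_k$, at an angle of order $\theta_k$. The logarithms of these five quantities are $O(k\ln k)=o(N_k)$. We also have $N_k\le1.01^k+1$ and
\begin{equation}\label{ratio}
4\le t_{k-1}/t_k\le4k,\qquad\sigma_k/\sigma_{k+1}=e^{(10\kappa+o(1))N_k}.
\end{equation}

Choose $\phi\in C^\infty(\R)$ with $\phi(0)=0$ such that $\phi'$ is odd and non-decreasing, $\phi'(s+1)=\phi'(s)+1$, and
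\[
\phi'(s)=Ks\ \text{ on }[0,\tfrac1{3K}],\qquad\phi'(\tfrac14)\le\tfrac25,\qquad\phi'=\tfrac12\ \text{ near }\tfrac12.
\]
Then for all integers $j$,
\begin{equation}\label{phi}
\phi(j+u)=\tfrac12j^2+ju+\phi(u),\qquad0\le\phi(\pm\tfrac12)\le\tfrac14-\tfrac1{40}.
\end{equation}
Let $\phi_k$ be the smooth function that equals $\phi$ on $[-\frac12,5N_k+\frac12]$ and is affine on each side of this interval. Fix a large $k_1$, and let $\Phi\in C^1(\R)$ vanish on $[0,\infty)$ and satisfy
\[
\Phi''(x_1)=\sum_{k\ge k_1}\frac{\theta_k}{\ell_k}\,\phi_k''\Big(\frac{x_1+r_k}{\ell_k}\Big).
\]
{\it Mirror $k$} is the part of the graph of $\Phi$ over $-r_k+\ell_k[-\frac12,5N_k+\frac12]$. Between mirrors $k-1$ and $k$ lies a straight {\it side} $\Pi_k$ with slope $-\beta_k$, where $\beta_k:=\sum_{j\ge k}(5N_j+1)\theta_j$.

With $\Psi$ a smooth convex function on $\R^d$ that vanishes on the unit ball and grows quadratically, we define the bounded convex domain
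\[
\Omega:=\{x\in\R^d\,|\,x_2>\Phi(x_1)+\Psi(x)\}.
\]
In cases (i) and (iii) it is $C^\infty$ because $\theta_k\ell_k^{-p}\to0$ for each $p$. In case (ii), the $k$-th term of $\Phi''$ is $O(8^k)$ on an interval of length at most $1/k!$. Hence $\Phi''\in L^p$ for all $p<\infty$, and $\partial\Omega$ is $C^{1,\alpha}$ for all $\alpha<1$. In all cases $\partial\Omega$ is smooth away from $\Sigma:=\partial\Omega\cap\{x_1=0\}$. Let
\[
\Omega_k:=\{x\in\bar\Omega\,|\,\operatorname{dist}(x,\Sigma)\ge r_k/2\},\qquad B_k:=\bar\Omega\cap B(-r_ke_1,3^{-k}\eps_k).
\]
Then \eqref{loglip} holds for $x\in\Omega_k$ with $\ell=\ell_k$ and $C$ independent of $k$. (In case (ii) and for large $k$, only the terms of $\Phi''$ with index at most $k$ are active on $\partial\Omega\cap B(x,\ell_k)$.)

We will also use that for $x\in B_k$ and $y\in B_{k+1}$,
\begin{equation}\label{dipole}
\nabla_x\nabla_yG(x,y)=c_d(r_k-r_{k+1})^{-d}\big(e_2\otimes e_2+o(1)\big),\qquad c_d:=2/|\mathbb S^{d-1}|.
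\end{equation}
To see this, dilate by $(r_k-r_{k+1})^{-1}$. The domains converge locally in $C^{1,1/2}$ to a half-space, and $B_k,B_{k+1}$ shrink to two boundary points at distance $1$. By \eqref{green} and boundary $C^{1,1/2}$ estimates in each variable, $\nabla_x\nabla_yG$ converges to its half-space counterpart, which is read off from the Poisson kernel $c_dx_2|x-y|^{-d}$.

\head{The Fields and the Packets}

Call $E:[-1,1]\times(\bar\Omega\setminus\Sigma)\to\R^d$ {\it admissible} if $|E|\le1$, if $|E(t,x)-E(t',x)|\le\mu(|t-t'|)$, and if
\[
|E(t,x)-E(t,x')|\le\ell_k^{-1}\mu(|x-x'|)\qquad\text{for all }k\ge k_1\text{ and }x,x'\in\Omega_k.
\]
These fields form a convex set that is compact under locally uniform convergence. A trajectory is {\it regular} on a compact time interval if it avoids $\Sigma$ and meets $\partial\Omega$ finitely many times, always transversally.

\begin{lemma}\label{L1}
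For admissible $E$ and $q=\pm1$, the trajectory through a.e.\ $z\in\Omega\times\R^d$ at time $0$ is regular on $[-1,1]$, and the resulting flow preserves Lebesgue measure. Regular trajectories persist under small perturbations of $(z,E)$. Their positions depend continuously on $(z,E)$, and so do their velocities away from the reflection times.
\end{lemma}

Let $M\ge1$ be a constant depending only on $\Omega$, to be chosen in \eqref{far}, and let $k_0$ be large. From now on, $o(1)$ refers to $k\to\infty$ and is uniform in $k_0$ and in the fields. Define the non-decreasing functions
\[
i_k(t):=\min\Big\{N_k,\frac{v_k(t-t_k)_+}{5\ell_k}\Big\},\qquad h_k(t):=\sigma_k\big(M+e^{-N_k/4}\Lambda^{i_k(t)}\big).
\]
Note that $i_k$ reaches $N_k$ at time $(1+o(1))t_k$.

Let $\calK$ be the set of pairs $(E,\tilde E)$ of admissible fields, with $E=0$ in case (iii), such that $H:=\tilde E-E$ vanishes for $t\le0$, and for each $k\ge k_0$ we have
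\begin{align}
\Big|H(t,x)-(-1)^k\sigma_k\frac{(t-t_{k+1})_+}{t_k}e_2\Big|&\le\frac{\sigma_k}{100}&&\text{on }[0,t_k]\times B_k,\label{K1}\\
|H(t,x)|&\le h_k(t)&&\text{on }[0,2t_{k-1}]\times\textstyle\bigcup_{j=k_0}^kB_j.\label{K2}
\end{align}
This set is compact and convex, and \eqref{K1} forces $\tilde E\ne E$. It is also non-empty. Indeed, take $E=0$ and
\[
\tilde E(t,x):=\sum_{j\ge k_0}(-1)^j\sigma_j\psi_j(x)\min\Big\{1,\Big(\frac{t-t_{j+1}}{t_j}-\frac1{200}\Big)_+\Big\}e_2,
\]
with $\psi_j$ a standard cutoff that equals $1$ on $B_j$ and is supported in the doubled ball. On $[0,2t_{k-1}]$ the terms with $j\le k-3$ vanish. Those with $j=k-1,k-2$ vanish until $i_k=N_k$, and are less than $h_k$ afterwards by \eqref{ratio}. So \eqref{K2} holds, and the other conditions are clear.

The following lemma is the core of the construction. We write $X_t$ and $\tilde X_t$ for the trajectories with charge $q$ in the fields $E$ and $\tilde E$ that start from the same point $z=(x,v)$ at time $0$.

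\begin{lemma}\label{L2}
If $K$ and then $k_0$ are large enough, then for all $(E,\tilde E)\in\calK$ and $k\ge k_0$ there are $\chi_k\in C_c(\Omega\times\R^d;[0,1])$ and functions $\omega_{k,q}\ge e^{-2\kappa N_k}$ on $\supp\chi_k$, with $\chi_k$ and $\chi_k\omega_{k,q}$ bounded and continuous in $(z,E,\tilde E)$, such that
\begin{equation}\label{vol}
\int\chi_k\,dz\ge2^{N_k}\sigma_k,
\end{equation}
and the following hold for all $z\in\supp\chi_k$ and $q\in Q$.

(a) We have $|x+r_ke_1|\le2\cdot4^{-k}\eps_k$ and $v=v_k(e_1+o(1))$, and neither trajectory is reflected during $[0,t_k/2]$. After projection to the $(x_1,x_2)$-plane, $x$ lies above $\Pi_k$, and the line $x+\R v$ has slope in $[-\beta_k-\theta_k,-\beta_k-\theta_k/3]$ and meets the line containing $\Pi_k$ at a point with $|x_1+r_k|\le\ell_k$.

(b) For all $t\in[0,2t_{k-1}]$ we have
\begin{gather}
|\tilde X_t-X_t|\le e^{\kappa N_k}\sigma_k\Lambda^{i_k(t)},\label{up}\\
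\big|\tilde X_t-X_t-(-1)^kq\,\omega_{k,q}(z)(t-t_k)_+e_2\big|\le\tfrac1{200}\,\omega_{k,q}(z)\,t_{k-1}.\label{out}
\end{gather}
\end{lemma}

\head{The Fixed Point}

Given $(E,\tilde E)\in\calK$, let {\it packet $k$} be $f^k:=A_k\chi_k$, with the constant $A_k>0$ determined by
\begin{equation}\label{norm}
c_d(r_{k-1}-r_k)^{-d}\,t_{k-1}\sum_{q\in Q}\int\omega_{k,q}f^k\,dz=\sigma_{k-1}.
\end{equation}
The lower bound on $\omega_{k,q}$, followed by \eqref{vol} and \eqref{ratio}, gives
\begin{equation}\label{mass}
\|f^k\|_{L^1}\le e^{3\kappa N_k}\sigma_{k-1},\qquad A_k\le2^{-N_k}e^{14\kappa N_k}\le e^{-0.6N_k}.
\end{equation}
Transport $f^k$ over $[-1,1]$ by the flows of $qE$ and $q\tilde E$, and let $\rho^k_q$ and $\tilde\rho^k_q$ be the resulting spatial densities. All speeds stay below $3v_k$, so Lemma \ref{L1} yields
\begin{equation}\label{dens}
\|\rho_q^k\|_\infty+\|\tilde\rho_q^k\|_\infty\le e^{-N_k/2}.
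\end{equation}
We now define
\[
E^*:=\sum_{k\ge k_0}\sum_{q\in Q}q\,\calE[\rho_q^k],\qquad\tilde E^*:=\sum_{k\ge k_0}\sum_{q\in Q}q\,\calE[\tilde\rho_q^k],
\]
and claim that $(E^*,\tilde E^*)\in\calK$ when $k_0$ is large. Both fields are admissible by \eqref{dens}, \eqref{loglip}, and \eqref{move} with $r=3v_k|t-t'|$. They agree for $t\le0$. In case (iii) we have $E^*=0$, since both species have the same trajectories in the zero field.

It remains to check \eqref{K1} and \eqref{K2}. Fix $k\ge k_0$, $t\in[0,2t_{k-1}]$, and $x\in\bigcup_{j=k_0}^kB_j$, and let $H^j$ be the contribution of packet $j$ to $(\tilde E^*-E^*)(t,x)$. Fix also an integer $J\ge 2$ with $(1+10\kappa/\nu)^J\ge4\nu$. If $j\le k+J$, then \eqref{ratio} gives $v_jt_{k-1}\le(4j)^{J+1}4^{-j}\eps_j$, so packet $j$ stays in $B_j$ during $[0,t]$ in both fields. We will repeatedly use
\begin{equation}\label{mu}
\mu(r)\le N_k^2r+e^{-N_k^2}.
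\end{equation}

{\it Packets $j\ge k+2$.} By \eqref{dens}, those with $j>k+J$ contribute $o(\sigma_k)$ in total. The others are at distance at least $r_k/4$ from $x$, and have mass at most $e^{-\kappa N_k}\sigma_k$ by \eqref{mass} and \eqref{ratio}. So they also contribute $o(\sigma_k)$.

{\it Packet $k$.} From \eqref{move}, \eqref{up}, \eqref{dens}, and \eqref{mu} we get
\begin{equation}\label{self}
|H^k|\le e^{-N_k/3}\sigma_k\Lambda^{i_k(t)}=o(h_k(t)).
\end{equation}
This bound holds at all points of $\Omega$.

{\it Packets $j\le k-1$.} Suppose that $t\le t_j/2$, which is automatic when $j\le k-2$. Then packet $j$ has not been reflected, so \eqref{K2}, admissibility, and \eqref{mu} show that $W:=\tilde X-X$ satisfies
\[
|\ddot W|\le2h_k(t)+\ell_k^{-1}N_k^2|W|\qquad\text{on }[0,t].
\]
Since $\ell_k^{-1}N_k^2t_{k-1}^2\to0$, this gives $|W|\le Ct_{k-1}^2h_k(t)$. By \eqref{move}, \eqref{dens}, and \eqref{mu}, these packets contribute $o(h_k(t))$ in total. If instead $j=k-1$ and $t>t_{k-1}/2$, then $h_k(t)\ge e^{-(1/4+\kappa)N_k}$. In this case \eqref{self} with $k-1$ in place of $k$ gives $|H^{k-1}|\le e^{-N_{k-1}/3}=o(h_k(t))$.

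{\it Packet $k+1$.} If $t>2t_k$, then $i_k(t)=N_k$, and \eqref{mass} gives $|H^{k+1}|\le e^{4\kappa N_k}\sigma_k=o(h_k(t))$. If $t\le2t_k$, we write
\[
H^{k+1}=-\sum_{q\in Q}q\int\!\!\int_0^1\nabla_x\nabla_yG\big(x,X_t+\tau(\tilde X_t-X_t)\big)(\tilde X_t-X_t)\,d\tau\,f^{k+1}\,dz.
\]
The segments here lie in the convex set $B_{k+1}$. So \eqref{green}, \eqref{out}, and \eqref{norm} yield
\begin{equation}\label{far}
|H^{k+1}|\le\tfrac12M\sigma_k
\end{equation}
for some $M$ depending only on the constant in \eqref{green} and on $d$. If $x\in B_k$, then \eqref{dipole} gives the more precise bound
\[
\Big|H^{k+1}-(-1)^k\sigma_k\frac{(t-t_{k+1})_+}{t_k}e_2\Big|\le\Big(\frac1{200}+o(1)\Big)\sigma_k.
\]

Summing these estimates proves \eqref{K2}. It also proves \eqref{K1}, because $h_k\le(M+1)\sigma_k$ on $[0,t_k]$.

The map $(E,\tilde E)\mapsto(E^*,\tilde E^*)$ is continuous. Indeed, along a convergent sequence in $\calK$, Lemmas \ref{L1} and \ref{L2} show that each $\rho_q^k(t)$ and $\tilde\rho_q^k(t)$ converges weak-$*$ in $L^\infty$. By \eqref{dens} the new fields converge pointwise, and hence locally uniformly. The Schauder--Tychonoff Theorem now provides a fixed point.

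At the fixed point, transport the continuous function $\sum_{k\ge k_0}f^k$ by the flows of $qE$ and of $q\tilde E$. Test functions satisfying \eqref{spec} are Lipschitz in time along regular trajectories, and the chain rule holds a.e.\ because the flows preserve measure. We therefore obtain two weak solutions on $[-1,1]$. They agree for $t\le0$, and \eqref{K1} shows that they differ on every interval $(0,t)$. In case (i) they are bounded by $\sum_ke^{-0.6N_k}\mathbf 1_{\{|v|\le3k!\}}$, and the supports of the $f^k$ escape to infinity. This proves Theorem \ref{T1}(i).

\head{Arrival at the Grazing Set}

In cases (ii) and (iii) all speeds are at most $3$, but at time $0$ the packets accumulate at $(0,e_1)\in\Gamma_0$. We now show that they come from a compact subset of $\Omega\times\R^d$.

Follow their particles backward in time, and project to the $(x_1,x_2)$-plane, so that they move to the left. Say that a particle is {\it launched from $\Pi_j$} if at some moment the following hold: it lies on or above $\Pi_j$ with $x_1\ge-\frac54r_j$; its tangent line meets the line of $\Pi_j$ at a point with $-\frac54r_j\le x_1\le0$; and its tangent line is steeper than $\Pi_j$ by an amount in $[\theta_j/3,2\beta_j]$. By Lemma \ref{L2}(a), packet $k$ is launched from $\Pi_k$.

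Consider a particle launched from $\Pi_j$, with $j$ large and velocity close to $e_1$. Over a horizontal distance $2r_{j-1}$, the force changes its slope by $O(r_{j-1})=o(\theta_j)$ in case (ii), and not at all in case (iii). So until its next reflection, and while $-\frac54r_{j-1}\le x_1\le-\frac23r_{j-1}$, its height above the line of $\Pi_j$ lies in
\[
[c\,\theta_jr_{j-1},\,C\beta_jr_{j-1}].
\]
Mirror $j-1$ rises only $O(N_j^2\ell_{j-1}\theta_{j-1})=o(\theta_jr_{j-1})$ above this line, so the particle passes over it. Since $\beta_j/\beta_{j-1}=O(1/j)$, the particle then hits $\Pi_{j-1}$ within distance $O(r_{j-1}/j)$ of that mirror, with relative slope $(1+o(1))\beta_{j-1}$. After this reflection it is launched from $\Pi_{j-1}$.

The total change of velocity during all such steps with indices at least $j$ is $O(r_{j-1}+\beta_{j-1})$, so the argument can be iterated. Fix a large $j$, take $k_0\ge j+10$, and let $t_*:=\frac34r_{j-1}$. At time $-t_*$, every particle of every packet has $-0.8r_{j-1}\le x_1\le-0.7r_{j-1}$ and is at least $c\theta_jr_{j-1}$ above $\Pi_j$. Its trajectory is regular on $[-t_*,0]$, so each packet is continuous at time $-t_*$ by Lemma \ref{L1}. Their sum converges uniformly, and so belongs to $C_c(\Omega\times\R^d)$. Taking $-t_*$ as the initial time proves Theorem \ref{T1}(ii,iii).

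\section{Proof of Lemma \ref{L2}}\label{S3}

We drop the index $k$ from $N_k,\sigma_k,\theta_k,\ell_k$, and let $S:=2^k$ and $\bar S:=v_kt_{k-1}/\ell\in[4S,4kS]$. In this section $C$ and $O(\cdot)$ depend only on $d$, while $C_K$ and $o(1)$ may also depend on $K$. All trajectories below come within $2\cdot4^{-k}\eps_k$ of $-r_ke_1$ and have speed at most $3v_k$, so they stay in $B_k$ during $[0,2t_{k-1}]$.

\head{Rescaling}

On $B_k$ we have $\Phi(-r_k+\ell\xi)=\Phi(-r_k)+\ell\theta(\phi_k(\xi)+\zeta\xi)$, with a constant $\zeta=O(N)$. Write
\[
t=t_k+\frac{\ell s}{v_k},\qquad X_t=-r_ke_1+\Phi(-r_k)e_2+\ell s(e_1+\theta\zeta e_2)+\ell\theta\,Y(s).
\]
Then $t\in[0,2t_{k-1}]$ corresponds to $s\in[-S,2\bar S-S]$, and the domain becomes
\begin{equation}\label{wall}
Y_2>\phi_k(s+\theta Y_1)+\theta\zeta Y_1.
\end{equation}
With dots now denoting derivatives in $s$, the reflection law is
\begin{equation}\label{law}
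\dot Y\mapsto\dot Y-2\,\frac{\dot Y\cdot p-\phi_k'}{|p|^2}\,p,\qquad p:=e_2-\theta(\phi_k'+\zeta)e_1.
\end{equation}
Between reflections we have $\ddot Y=F:=\gamma qE$, where $\gamma:=\ell\theta^{-1}v_k^{-2}$, and similarly for $\tilde E$. For both fields,
\begin{equation}\label{F}
|F|\le8^{-k}.
\end{equation}
In cases (i) and (ii) this holds because $\gamma\le8^{-k}$, and in case (iii) because $E=0$ and $|\tilde E|\le h_k\le\theta$ on $B_k$. Note that $8^{-k}N^2\bar S^2\to0$, and that $\theta$ is smaller than any power of $S^{-1}$.

Let $\delta$ denote the difference of a quantity along an $\tilde E$-trajectory and an $E$-trajectory. Admissibility and \eqref{mu} give
\begin{equation}\label{dF}
|\delta F-\gamma qH(t,\tilde X_t)|\le8^{-k}N^2|\delta Y|+e^{-N^2/2}.
\end{equation}
The same holds with $H=0$ for two $E$-trajectories.

\head{A Single Reflection}

Let $\hat Y\in\R^{d-1}$ consist of the components of $Y$ other than $Y_2$. For an integer $j$ and $m\in\{1,2\}$, the {\it $(j,m)$-state} of a trajectory at time $s$ is $Z=(a,b,w)$, where
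\[
a:=Y_2+(j-s)\dot Y_2-\tfrac12j^2,\qquad b:=\dot Y_2-j+\tfrac m2,\qquad w:=\big(\hat Y+(j-s)\dot{\hat Y},\dot{\hat Y}\big).
\]
It is constant during free flight with $F=0$. By \eqref{phi}, $a=b=0$ describes the chord of the graph of $\phi$ from $j-m$ to $j$. We use the norm $\|Z\|:=\max\{|a|,\frac12|b|,|w|\}$.

We consider reflections of three {\it types} $(m,m')\in\{(2,2),(2,1),(1,2)\}$. For each type let
\[
U_*:=\frac{m'-m}4,\qquad a_*:=\frac{mU_*+U_*^2}{2K},\qquad\lambda:=\frac{8Km'}{m+m'}.
\]
The respective values of $Ka_*$ are $0,-\frac7{32},\frac5{32}$, and the product of the three values of $\lambda$ is $\Lambda$. For $i=1,2,3$ let
\[
\calR^i_{m,m'}:=\{(a,b)\,|\,|a-a_*|\le10iK^{-2}\text{ and }|b|\le2iK^{-1}\}.
\]

\begin{lemma}\label{L3}
Let $K$ and then $k$ be large, and let $0\le j\le5N$. Assume \eqref{F}, and that the $(j,m)$-state $Z$ at time $j-\frac12$ has $(a,b)\in\calR^3_{m,m'}$ and $|w|\le S$. Then the trajectory has exactly one reflection in $I:=[j-\frac12,j+m'-\frac12]$, which is transversal, and its $(j+m',m')$-state $Z'$ at the end of $I$ satisfies the following.

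(a) We have $a',b'=O(1/K)$, and $\dot{\hat Y}$ changes by $O(8^{-k})$ on $I$. If $(a,b)\in\calR^1_{m,m'}$, then $|a'|\le1/K$ implies $|b'|\le2/K$, and $a=a_*\pm10K^{-2}$ implies $\pm a'>1/K$.

(b) If two such trajectories satisfy $|\delta F|\le\eta+8^{-k}N^2|\delta Y|$ on $I$, then $|\delta Y|\le C_K(\|\delta Z\|+\eta)$ on $I$, and
\begin{equation}\label{step}
|\delta a'-\lambda\,\delta a|+\Big|\delta b'-\frac\lambda{m'}\,\delta a\Big|+|\delta w'|\le C\|\delta Z\|+C_K\eta.
\end{equation}
\end{lemma}

\begin{proof}
First set $\theta=0$ in \eqref{wall}--\eqref{law}, and $F=0$. Then $\hat Y$ moves freely, and the reflection is $\dot Y_2\mapsto2\phi_k'-\dot Y_2$. By \eqref{phi}, the incoming line meets the mirror at $s=j+U/K$, with $|U|\le\frac13$, when
\[
Ka=\big(\tfrac m2-b\big)U+\tfrac12U^2.
\]
At $(U,b)=(U_*,0)$ the right-hand side equals $Ka_*$ and has $U$-derivative $\frac{m+m'}4\ge\frac34$. So on $\calR^3_{m,m'}$ there is a smooth solution with
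\[
U=U_*+O(1/K),\qquad\partial_aU=\frac{4K}{m+m'}+O(1),\qquad|\partial_bU|\le\tfrac12.
\]
The outgoing line has
\[
b'=2(U-U_*)-b,\qquad a'=m'b'+K^{-1}\big[\tfrac12U^2-\big(\tfrac{m'}2+b'\big)U\big],
\]
and the bracket is less than $\frac12$ in absolute value. Hence $a',b'=O(1/K)$, and $|a'|\le1/K$ implies $|b'|\le\frac3{2K}$. Differentiation gives \eqref{step} with $\eta=0$. If $a=a_*$ and $|b|\le2/K$, then $|b'|\le4/K$ and $|a'|\le9/K$. Since $\partial_aa'\ge2K$, the last claim in (a) follows.

By \eqref{phi}, the trajectory is at least $\frac1{40}-O(1/K)$ above the mirror at both ends of $I$. Its height above the mirror is concave on each side of the reflection, and has one-sided derivatives $\pm\frac{m+m'}4+O(1/K)$ there. So there is no other contact.

All these inequalities have room to spare. Now restore $\theta$, still with $F=0$. Since $j,|\zeta|,|w|\le CS$, the Implicit Function Theorem shows that the reflection time $\tau(Z)$ and the map $T(Z):=Z'$ change by $o(1)$ in $C^1$, on a neighborhood of the allowed states. By \eqref{law}, the jump of $\dot{\hat Y}$ is $O(\theta N)$.

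Finally, restore $F$. During flight the state satisfies $\dot Z=P(s)F$, with a bounded matrix $P(s)$. So the reflection time $s_*$ and the final state satisfy
\[
s_*=\tau(Z+\Delta_-),\qquad Z'=T(Z+\Delta_-)+\Delta_+,
\]
where $\Delta_\mp=O(8^{-k})$ are the integrals of $PF$ over the parts of $I$ before and after $s_*$. This proves (a). For two trajectories we have
\[
\|\delta\Delta_\pm\|\le C\sup_I|\delta F|+C8^{-k}|\delta s_*|,\qquad|\delta s_*|\le C(\|\delta Z\|+\|\delta\Delta_-\|).
\]
Thus $\|\delta\Delta_\pm\|\le C\sup_I|\delta F|+o(1)\|\delta Z\|$. The velocity jumps are $O(1)$, so also $\sup_I|\delta Y|\le C_K(\|\delta Z\|+\sup_I|\delta F|)$. The hypothesis in (b) now gives $\sup_I|\delta F|\le2\eta+o(1)\|\delta Z\|$, and (b) follows.
\end{proof}

\head{Construction of the Packet}

An {\it itinerary} is a sequence $m_0,\dots,m_{3N+1}$ with $m_0=m_{3N+1}=2$, in which each block $(m_{3i+1},m_{3i+2},m_{3i+3})$, $0\le i<N$, is either $(2,1,2)$ or $(1,2,2)$. There are $2^N$ of them. Given one, let $j_n:=m_1+\dots+m_n$, so that $j_0=0$ and $j_{3i}=5i$. Let $Z_n=(a_n,b_n,w_n)$ be the $(j_n,m_n)$-state at time $j_n-\frac12$, and let $\lambda_n$ and $\calR^i_n$ correspond to the type $(m_n,m_{n+1})$.

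Each type occurs exactly once among the steps $n=3i,3i+1,3i+2$. Hence for every itinerary,
\begin{equation}\label{sync}
C_K^{-1}\Lambda^{i_k(t)}\le\lambda_0\cdots\lambda_{n-1}\le C_K\Lambda^{i_k(t)}\qquad\text{when }s\in[j_n-\tfrac12,j_{n+1}-\tfrac12].
\end{equation}

Take continuous cutoffs with values in $[0,1]$: for each type, one that equals $1$ on $\calR^1_{m,m'}$ and is supported in $\calR^2_{m,m'}$, and one that equals $1$ for $|w|\le1$ and vanishes for $|w|\ge2$. Call them $\psi_{m,m'}$ and $\psi$. To the $E$-trajectory with state $Z_0$ at $s=-\frac12$ we assign the weight
\[
\psi(w_0)\sum_{\text{itineraries}}\ \prod_{n=0}^{3N}\psi_{m_n,m_{n+1}}(a_n,b_n),
\]
where a product is zero as soon as one factor is. This does not depend on $q$, because $E=0$ when there are two species. Lemma \ref{L3}(a) keeps $|w_n|\le CN\le S$, so Lemmas \ref{L3} and \ref{L1} show that the weight is well defined and continuous in $(Z_0,E)$. At most one itinerary contributes, since $\calR^2_{2,1}\cap\calR^2_{2,2}=\emptyset$.

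If $(a_0,b_0)\in\calR^3_0$ and $|w_0|\le3$, then \eqref{F} gives $Y_2=a_0+(b_0-1)s+o(1)$ and $\dot Y_2=b_0-1+o(1)$ on $[-S,-\frac12]$. The wall there is at height $\phi(\frac12)-\frac14-\frac s2+o(1)$, so by \eqref{phi} no reflection occurs. Let $\chi_k(z)$ be the above weight if such a trajectory passes through $z$ at $t=0$, and $0$ otherwise. The $\tilde E$-trajectory from the same $z$ obeys the same formulas, and Lemma \ref{L2}(a) follows from them.

To prove \eqref{vol}, fix an itinerary, $|b_0|\le2/K$, and $|w_0|\le1$, and regard all states as functions of $a_0\in I_0:=[-1/K,1/K]$. Suppose that on a closed interval $I_n$, the range of $a_n$ is $I_0$ and $|b_n|\le2/K$. Pass to a subinterval on which the range of $a_n$ is exactly the $a$-side of $\calR^1_n$. By Lemma \ref{L3}(a), it contains a closed interval $I_{n+1}$ on which the range of $a_{n+1}$ is $I_0$ and $|b_{n+1}|\le2/K$. The weight equals $1$ on $I_{3N+1}$.

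Compare two points of $I_{3N+1}$ at which $a_{3N+1}=\pm1/K$. For large $K$, \eqref{dF} and \eqref{step} give
\[
\|\delta Z_{n+1}\|\le e^{\kappa/10}\lambda_n\|\delta Z_n\|+C_Ke^{-N^2/2},
\]
and so $|I_{3N+1}|\ge\Lambda^{-N}e^{-0.4\kappa N}$. These intervals are disjoint for different itineraries. The flow preserves measure, and the Jacobian of $Z_0\mapsto(X,V)$ is $(\ell\theta^2v_k)^d=e^{o(N)}$. Integrating in $(b_0,w_0)$, we obtain
\[
\int\chi_k\,dz\ge2^N\Lambda^{-N}e^{-0.4\kappa N-o(N)}\ge2^N\sigma.
\]

\head{Growth of the Separation}

Fix $z\in\supp\chi_k$ and $q\in Q$, let $\iota:=(-1)^kq$, and compare the $\tilde E$- and $E$-trajectories from $z$.

{\it Before the mirror.} On $[-S,-\frac12]$, \eqref{K1} and \eqref{dF} give $|\delta Y|\le C\gamma\sigma S^2$, and then
\[
\Big|\delta F-\iota\gamma\sigma\frac{(t-t_{k+1})_+}{t_k}e_2\Big|\le\frac{\gamma\sigma}{50}.
\]
We have $\delta a_0=\int_{-S}^{-1/2}|s|\,\delta F_2\,ds$, and similar formulas hold for $\delta b_0$ and $\delta w_0$. Since $t/t_k=1+s/S$, $t_{k+1}\le t_k/4$, and $\int_{1/4}^1(1-r)(r-\frac14)\,dr=\frac9{128}$, we find
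\[
\tfrac1{20}\gamma\sigma S^2\le\iota\,\delta a_0\le\gamma\sigma S^2,\qquad|\delta w_0|\le\tfrac1{50}\gamma\sigma S^2,\qquad|\delta b_0|\le2\gamma\sigma S.
\]
In particular, $\iota\,\delta a_0=\|\delta Z_0\|$.

{\it Along the mirror.} We claim that for $0\le n\le3N+1$,
\begin{equation}\label{cone}
\iota\,\delta a_n=\|\delta Z_n\|,\qquad e^{-\kappa n/10}\le\frac{\|\delta Z_n\|}{\lambda_0\cdots\lambda_{n-1}\|\delta Z_0\|}\le e^{\kappa n/10}.
\end{equation}
Assume this for some $n\le3N$. Since $\sigma\Lambda^N=e^{-\kappa N}$, we have $\|\delta Z_n\|\le e^{-\kappa N/2}$. The $E$-trajectory has $(a_n,b_n)\in\calR^2_n$, so Lemma \ref{L3} applies to both trajectories. By \eqref{K2} and \eqref{dF}, we can take $\eta=2\gamma h_k(t)$, with $t$ the end of the step. Then \eqref{sync} and \eqref{cone} give
\[
\frac\eta{\|\delta Z_n\|}\le C_KS^{-2}\big(M+e^{-N/4+\kappa N}\big)=o(1).
\]
So the right-hand side of \eqref{step} is at most $C\|\delta Z_n\|$. Since $\lambda_n\ge2K$, this proves \eqref{cone} for $n+1$ when $K$ is large.

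Let $b_*:=\iota\,\delta b_{3N+1}$ and $\omega_{k,q}(z):=v_k\theta b_*$. The latter is continuous in $(z,E,\tilde E)$ by Lemma \ref{L1}. The last step has $m'=2$, so \eqref{step} and \eqref{cone} yield
\begin{equation}\label{exit}
|\delta a_{3N+1}|\le3b_*,\qquad|\delta w_{3N+1}|\le\frac{Cb_*}K,\qquad e^{-0.4\kappa N}\le\frac{b_*}{\sigma\Lambda^N}\le e^{0.4\kappa N}.
\end{equation}
In particular, $\omega_{k,q}\ge e^{-2\kappa N}$. For $s\le5N+\frac32$, the bounds above, Lemma \ref{L3}(b), and \eqref{sync} prove \eqref{up}, and also show that $|\delta Y|\le C_Kb_*$.

{\it After the mirror.} For $s\ge5N+\frac32$, both trajectories have $\dot Y_2=5N+1+O(1/K)$, while the wall has slope $5N+\frac12+o(1)$. So they are not reflected again before time $2t_{k-1}$. By \eqref{exit} we have $\gamma h_k\bar S^2=o(b_*)$. Integrating \eqref{dF} twice, we obtain first $|\delta Y|\le Cb_*\bar S$ and then
\[
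|\delta Y(s)-\iota b_*s_+e_2|\le\Big(\frac CK+o(1)\Big)b_*\bar S.
\]
This also holds for $s\le5N+\frac32$, because $N=o(\bar S)$. Take $K$ so large that $C/K\le\frac1{400}$, and multiply by $\ell\theta$. Since $\ell s=v_k(t-t_k)$ and $\ell\bar S=v_kt_{k-1}$, this is \eqref{out}. Together with \eqref{exit}, it also proves \eqref{up} after the mirror. The proof of Lemma \ref{L2} is complete.

\section{Proof of Theorem \ref{T2}}\label{S4}

Let $f$ be a weak solution with bounded velocity support, taken weak-$*$ continuous in time. Testing with Lipschitz functions $\psi$ of $x$ alone shows that mass is conserved and that
\[
\Big|\int\psi\,(\rho(t)-\rho(t'))\,dx\Big|\le C|t-t'|\,\|\nabla\psi\|_{L^1}.
\]
Take $\psi$ to be $\nabla_xG(x,\cdot)$, cut off within distance $|t-t'|$ of $x$. Then \eqref{green} shows that $E$ is log-Lipschitz in $t$, and it is log-Lipschitz in $x$ by \eqref{loglip}.

Let $d_\Omega$ be the distance to $\partial\Omega$. We may assume that the mass is positive. Since $\rho\ge0$ is bounded, Hopf's Lemma gives
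\begin{equation}\label{hopf}
E\cdot\nn\ge c\int_\Omega d_\Omega\,\rho\,dy\ge c'>0\qquad\text{on }[0,T]\times\partial\Omega.
\end{equation}
As in \cite{HZ}, we first show that particles cannot reach the singular set.

\begin{lemma}\label{L4}
Let $E$ be log-Lipschitz on $[0,T]\times\bar\Omega$ with $E\cdot\nn\ge c'>0$. For all $r,R>0$ there is $r'>0$, depending on $E$ only through these bounds and $\|E\|_\infty$, with the following property. A trajectory with speed at most $R$ that is at distance at least $r$ from $\Gamma_0$ at some time exists on all of $[0,T]$, and stays at distance at least $r'$ from $\Gamma_0$.
\end{lemma}

\begin{proof}
Near $\partial\Omega$, the function $y:=d_\Omega(X)$ satisfies $\ddot y=-g$ between reflections, where
\[
g:=-V\cdot\nabla^2d_\Omega(X)V-E\cdot\nabla d_\Omega(X).
\]
Since $d_\Omega$ is concave, we have $c\le g\le C$ in a thin collar of $\partial\Omega$. Since $\nabla^2d_\Omega\nabla d_\Omega=0$, the first term involves only the component of $V$ orthogonal to $\nabla d_\Omega$, which is Lipschitz in time even across reflections. So $g$ is log-Lipschitz in time, regardless of the number of reflections.

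If $y+\dot y^2$ is small at one time, then $c\le g\le C$ shows that it stays comparable to this value throughout the same flight. Let $u_n,u_{n+1}$ be the normal speeds at the ends of such a flight. Its duration $\tau_n$ is comparable to both. Since $\int\dot y\,dt=0$ over the flight, for any value $\bar g$ taken by $g$ on it we have
\[
|u_{n+1}^2-u_n^2|=2\Big|\int(g-\bar g)\dot y\,dt\Big|\le C\tau_nu_n\mu(u_n).
\]
Hence $\big|\ln|\ln u_{n+1}|-\ln|\ln u_n|\big|\le C\tau_n$. Summing over flights, we see that a trajectory which comes within a small distance $\eta$ of $\Gamma_0$ stays within $C\eta^{c}$ of it for as long as it exists in $[0,T]$, with $c>0$ depending on $T$. This gives $r'$. It also bounds the time between reflections from below, so the trajectory exists on $[0,T]$.
\end{proof}

Consider two trajectories as in the lemma, with accelerations $F_1,F_2$, starting from $z_1,z_2$ at time $s$. Let $\eta(t):=|z_1-z_2|+\int_s^t|F_1-F_2|$. While $\eta$ is small, we have
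\begin{equation}\label{comp}
|X_1(t)-X_2(t)|\le C\eta(t),
\end{equation}
and the same holds for the velocities, except between corresponding reflections. Indeed, suppose that one particle reaches the wall when the phase points are $\eta'$ apart. By uniform transversality, the other does so within time $C\eta'$. Since $\nn$ is Lipschitz, they are at most $C\eta'$ apart after both reflections. This happens a bounded number of times.

Next we show that $f$ is carried by the flow. The flow preserves measure, by the argument in Section \ref{S5}. Let $E_\eps$ be a mollification of an extension of $E$, so that $|E_\eps-E|\le C\mu(\eps)$ and $|\nabla E_\eps|\le C|\ln\eps|$. Lemma \ref{L4} applies to $E_\eps$ uniformly for small $\eps$.

Take $\psi\in C_c^\infty(\Omega\times\R^d)$ supported in the set $D_{r,R}$ of points with $|v|<R$ and distance more than $r$ from $\Gamma_0$. Let $\varphi_\eps(s,z)$ be the value of $\psi$ at time $t$ along the $E_\eps$-trajectory through $z$ at time $s$. This function vanishes near $\Gamma_0$ and satisfies \eqref{spec}. By \eqref{comp} and Gronwall's inequality it is Lipschitz, with
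\[
|\nabla_v\varphi_\eps(s,\cdot)|\le C_\psi\,\eps^{-C_0(t-s)},
\]
where $C_0$ depends on $r,R$ but not on $\psi$. The weak formulation now gives
\[
\Big|\int f(t)\psi\,dz-\int f(s)\varphi_\eps(s,\cdot)\,dz\Big|\le C_\psi\,\mu(\eps)\eps^{-C_0(t-s)},
\]
which tends to $0$ if $t-s\le(2C_0)^{-1}$. For such $s$, the function $f(t)$ therefore agrees a.e.\ on $D_{r,R}$ with $f(s)$ transported by the flow. By Lemma \ref{L4}, each trajectory stays in one such set during $[0,T]$, so finitely many iterations show that $f(t)$ is the push-forward of the initial data.

Finally, consider two solutions, and let $\bar\eta(t)$ be the supremum of $\eta(t)$ over pairs of their trajectories that start from the same point of the initial support. By \eqref{comp}, \eqref{move}, and \eqref{loglip}, we have $\bar\eta(t)\le C\int_0^t\mu(\bar\eta(s))\,ds$ while $\bar\eta$ is small. Osgood's Lemma gives $\bar\eta\equiv0$, so the two solutions coincide.

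\section{Proof of Lemma \ref{L1}}\label{S5}

A regular trajectory lies in some $\Omega_k$, near which $E$ is log-Lipschitz. So it is the only solution to its ODE between reflections. By the Arzel\`a--Ascoli Theorem, trajectories with nearby data and fields stay close to it up to its first reflection. Transversality makes them reflect exactly once, at a nearby time and point. Repeating this finitely many times proves persistence and continuity. The same argument applies to smooth approximations of $E$.

By time reversal it suffices to consider $t\ge0$. Let $O_t$ be the open set of points whose trajectories are regular on $[0,t]$ and have $X_t\in\Omega$. For smooth fields the flow preserves measure on $O_t$, by Liouville's Theorem and because reflection preserves the flux $|v\cdot\nn|\,dv\,dS\,dt$. Approximating $E$ and using Fatou's Lemma, we get
\begin{equation}\label{meas}
|\{z\in O_t\,|\,(X_t,V_t)\in A\}|\le|A|
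\end{equation}
for open $A$, and hence for all Borel $A$. The inverse flow satisfies the same bound, so the flow preserves measure on $O_t$.

Now restrict to bounded initial velocities. If a regular trajectory has $X_t\in\partial\Omega$, then for all small $h>0$ it starts in $O_{t-h}$ and has $d_\Omega(X_{t-h})\le Ch$. By \eqref{meas} and Fatou's Lemma, such trajectories form a null set for each $t$.

It remains to consider trajectories that first cease to be regular at some time $\bar t\le1$. Either $X_{\bar t}\in\Sigma$, or the trajectory stays in some $\Omega_k$ up to time $\bar t$ and $X_{\bar t}\in\partial\Omega$. In the second case, $|V\cdot\nabla d_\Omega(X)|$ is Lipschitz in time near the wall. It must tend to $0$ at $\bar t$, since otherwise the trajectory would still be regular.

Fix $k$ and a small $h>0$. At the last multiple of $h$ before $\bar t$, the phase point then lies in
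\[
\{\operatorname{dist}(x,\Sigma)\le Ch\}\ \cup\ \{x\in\Omega_k\text{ and }d_\Omega(x)+|v\cdot\nabla d_\Omega(x)|\le C_kh\}.
\]
For bounded velocities this set has measure at most $C_kh^2$. Summing \eqref{meas} over the $O(1/h)$ multiples of $h$ in $[0,1]$ shows that the initial points in question have outer measure at most $C_kh$. Letting $h\to0$ and taking the union over $k$ finishes the proof.

\end{document}
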